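\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\theoremstyle{definition}
\newtheorem{defi}{Definition}[section]
\newtheorem{hyp}{Assumption}[section]
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}{Lemma}[section]
\numberwithin{equation}{section}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\one}{\mathbf{1}}

\title{Deconvolution of a random scenery and the critical moment for reconstruction along a recurrent walk}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
An i.i.d.\ colouring of $\ZZ^d$, $d\le 2$, is read along one path of a recurrent random walk whose positions are hidden. We ask how heavy the tails of the steps may be if the colouring is to be recovered. For symmetric walks whose characteristic function has no flat part, we prove that a finite moment $\EE(\log^+|S_1|)^\beta$ for some $\beta>2$ is enough, with any number of colours. The exponent $2$ cannot be lowered: reconstruction fails for such a walk on $\ZZ$ with all logarithmic moments of order $\beta<2$ and arbitrarily small entropy. This determines the critical exponent in a question of den Hollander and Steif for this class of walks, and disproves the entropy conjecture as they state it. The proof combines a deconvolution of the hidden translations with a test that locates the walker in a known scenery.
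\end{abstract}

\section{Introduction}

Many data sets record a fixed pattern through translations that are random and unobserved. Scenery reconstruction is an extreme case, since each translation reveals a single pixel. The problem goes back to den Hollander and Keane and to Benjamini and Kesten \cite{BK}, and it is surveyed in \cite{dHS}. Some sceneries cannot be told apart \cite{Li}, so one asks for the recovery of almost every scenery. Our goal is to find the tail condition on the walk under which this is possible.

Let $\cC$ be a finite set of at least two colours, and let $\mu$ be a law with full support on $\cC$. The scenery $\xi=(\xi(x))_{x\in\ZZ^d}$ has independent coordinates of law $\mu$. Let $S$ be an independent random walk started at $0$, with step law $p$ and $t$-step law $p_t$. The data are
\begin{equation}\label{model}
Y_t=\xi(S_t),\qquad t\ge 0 .
\end{equation}
For a symmetric walk and a function $h$ of the colour, one has $\EE[h(Y_t)\mid\xi]=(h(\xi)*p_t)(0)$. Averaging over the hidden translation therefore convolves the pattern with a known kernel. Bigot, Christophe and Gadat \cite{BCG} used this observation to estimate a randomly translated template on a compact group by Fourier deconvolution, and it is our starting point. Model \eqref{model} has no independent replicates, and the convolution is seen at one point only. We deconvolve the means of all products of observations instead, and an entropy argument replaces the replicates.

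On $\ZZ$, Matzinger \cite{Ma} treated two colours and the simple walk. L\"owe, Matzinger and Merkl \cite{LMM} allowed bounded jumps when there are more colours than steps, and later work of Lember and Matzinger on two colours is described in \cite{dHS}. For unbounded jumps, the closest result is due to Hart, Machado and Matzinger \cite{HMM}, who need five colours and a sufficiently fast exponential tail. On $\ZZ^2$, L\"owe and Matzinger \cite{LM} treated the simple walk with a very large number of colours. Fourier methods have been applied to sceneries on finite groups, see \cite{FTY} and the references therein. Den Hollander and Steif \cite[Section 4]{dHS} ask whether reconstruction is possible for an arbitrary recurrent walk (Question 7). They also ask whether it is possible as soon as the entropy of $p$ is smaller than that of $\mu$ (Question 6), a conjecture that they attribute to \cite{LMM}.

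The main difficulty with heavy tails is that recurrence alone gives no local limit theorem and no bound on the size of the jumps \cite{Sh}. We therefore work only with the return probabilities. Our test for locating the walker is inspired by the multilinear forms used for directed polymers \cite{La,BL}, and a related role of recurrence for general walks appears in \cite{JL}. Here the same colours are read many times, so the independence in time available for polymers is lost. Our weak limit argument resembles mixing arguments in operator algebras \cite{Po}, and we use Schur's multiplier trick \cite{Wi}. A link between scenery reconstruction and filtering was pointed out in \cite{vH}.

Section \ref{sec:est} defines the estimator and states the assumptions. Section \ref{sec:res} gives the two theorems. Appendix \ref{app:proofs} contains the proofs, and Appendix \ref{app:back} lists the standard facts that they use.

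\section{Scenery estimation via deconvolution on the lattice}\label{sec:est}

\subsection{Convolution operators in $L^2(\Omega)$}

Let $\Omega=\cC^{\ZZ^d}$ carry the product topology and the law of $\xi$. A function on $\Omega$ is \emph{local} if it depends on finitely many sites. We write $|x|$ for the sup norm on $\ZZ^d$, and $\mathrm{Aut}(p)$ for the group of $\gamma\in GL_d(\ZZ)$ that preserve $p$.

\begin{defi}
Two sceneries are \emph{equivalent} if $\zeta'=\zeta\circ\sigma$ for a map $\sigma(x)=\gamma x+z$ with $\gamma\in\mathrm{Aut}(p)$ and $z\in\ZZ^d$. \emph{Reconstruction is possible} if some measurable function of $(Y_t)_{t\ge0}$ is almost surely equivalent to $\xi$.
\end{defi}

For such a map put $U_\sigma\psi(\zeta)=\psi(\zeta\circ\sigma)$, and write $T_z$ when $\sigma$ is the translation by $z$. For $a\in\ell^1(\ZZ^d)$ put $a(T)=\sum_x a(x)T_x$, and let $P=p(T)$. Multiplication by $\psi$ is denoted by $M_\psi$. A function $h$ on $\cC$ is identified with $\zeta\mapsto h(\zeta(0))$. Then
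\begin{equation}\label{words}
\EE\Big[\prod_{t=0}^{l}h_t(Y_t)\,\Big|\,\xi\Big]=\big(M_{h_0}PM_{h_1}\cdots PM_{h_l}1\big)(\xi).
\end{equation}

\begin{defi}
$\cU$ is the closed linear span in the complex space $L^2(\Omega)$ of the functions \eqref{words}. It is the smallest closed subspace that contains $1$ and is invariant under $P$ and all the $M_h$.
\end{defi}

We fix a real two-valued function $\varphi$ on $\cC$ with mean $0$ and variance $1$. We put $\varphi_x=\varphi(\xi(x))$ and $\varphi_F=\prod_{x\in F}\varphi_x$. The $\varphi_F$ are orthonormal, and $\varphi^2$ is an affine function of $\varphi$.

\subsection{Construction of the estimator}

Consider the conditional law of $\xi$ given $(Y_t)_{t\ge0}$. The estimator $\hat\xi$ is its heaviest atom, with ties broken lexicographically. If there is no atom, $\hat\xi$ is a fixed scenery.

Three facts will show that this law is carried by one equivalence class. First, the convolutions can be inverted, in the sense that $\cU$ contains every function invariant under the symmetries of $p$. Second, revealing the scenery seen from $S_n$, for large $n$, hardly changes the conditional means of functions in $\cU$. Third, once that scenery is revealed, the starting point can be found up to a bounded error.

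\subsection{Regularity assumptions on the step law $p$}

\begin{hyp}\label{H1}
The law $p$ is symmetric, its support generates $\ZZ^d$, and the walk is recurrent. In particular $d\in\{1,2\}$.
\end{hyp}

\begin{hyp}\label{H2}
Every level set of the characteristic function $\hat p$ has Lebesgue measure zero.
\end{hyp}

Assumption \ref{H2} is used only for the deconvolution. By analyticity it holds for walks with an exponential moment, and for $p(x)\propto|x|^{-1-\alpha}$ on $\ZZ\setminus\{0\}$. It is also generic. Suppose that $\hat p_s=A+sB$, where $B$ has null level sets. Level sets that belong to different values of $s$ meet in null sets, so Assumption \ref{H2} fails for at most countably many $s$. In the same way, mixing any $p$ with the simple walk gives Assumption \ref{H2} for all but countably many weights.

\section{Upper and lower bounds on the critical moment}\label{sec:res}

The first theorem shows that a logarithmic moment suffices.

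\begin{thm}\label{th:up}
Suppose that Assumptions \ref{H1} and \ref{H2} hold, and that $\EE(\log^+|S_1|)^\beta<\infty$ for some $\beta>2$. Then, for every $\mu$, the estimator $\hat\xi$ is almost surely equivalent to $\xi$.
\end{thm}

The theorem applies with two colours, in both dimensions. It covers steps with infinite variance or infinite mean, and walks whose Green function diverges arbitrarily slowly. No relation between the entropies of $p$ and $\mu$ is needed. The second theorem shows that the exponent is optimal.

\begin{thm}\label{th:low}
For every $\eta>0$ there is a step law on $\ZZ$ that satisfies Assumptions \ref{H1} and \ref{H2}, has entropy less than $\eta$, and satisfies $\EE(\log^+|S_1|)^\beta<\infty$ for all $\beta<2$, but for which reconstruction is impossible for every $\mu$.
\end{thm}

Thus the entropy conjecture is false in the form stated in \cite{dHS}, where unbounded steps are allowed. We do not settle the endpoint $\beta=2$, asymmetric walks, or walks that violate Assumption \ref{H2}. We make no claim about the cost of computing $\hat\xi$.

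\appendix
\section{Technical Appendix}\label{app:proofs}

\subsection{Proof of Theorem \ref{th:up}}

\subsubsection{Reduction to three propositions}

Extend $S$ to negative times by an independent copy. Put
\[
\xi_n=\xi(S_n+\cdot),\qquad \cF=\sigma(Y_t,\ t\ge0),\qquad \cG_n=\sigma(Y_0,\dots,Y_n,\xi_n).
\]

\begin{prop}\label{p:dec}
There is a finite group $\Gamma\subset\mathrm{Aut}(p)$ such that $\cU$ is the space of $\Gamma$-invariant functions in $L^2(\Omega)$.
\end{prop}

\begin{prop}\label{p:pred}
Along a sequence of even integers $n\to\infty$, one has $\EE[\psi(\xi)\mid\cG_n]\to\EE[\psi(\xi)\mid\cF]$ in $L^2$ for every $\psi\in\cU$.
\end{prop}

\begin{prop}\label{p:track}
For every $\delta>0$ there is $r$ such that, for all large even $n$, some $\cG_n$-measurable $Z_n\in\ZZ^d$ satisfies $\PP(|S_n+Z_n|\le r)\ge1-\delta$.
\end{prop}

Let $\xi^{(n)}$ be a conditionally independent copy of $\xi$ given $\cG_n$, and let $\xi'$ be one given $\cF$. With probability at least $1-2\delta$, both $\xi$ and $\xi^{(n)}$ are translates of $\xi_n(Z_n+\cdot)$ by at most $r$.

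Let $\gamma,\gamma'$ be independent and uniform on $\Gamma$. For local functions $\psi_1,\psi_2$ with $\Gamma$-averages $\tilde\psi_1,\tilde\psi_2$,
\[
\EE[\psi_1(\xi\circ\gamma)\psi_2(\xi^{(n)}\circ\gamma')]=\EE\big[\EE(\tilde\psi_1\mid\cG_n)\,\EE(\tilde\psi_2\mid\cG_n)\big].
\]
By Propositions \ref{p:dec} and \ref{p:pred}, the pair $(\xi\circ\gamma,\xi^{(n)}\circ\gamma')$ converges in law along a subsequence to $(\xi\circ\gamma,\xi'\circ\gamma')$. The pairs $(\zeta,\zeta\circ\sigma)$, with $\sigma$ in a given finite set, form a closed set. By the portmanteau theorem, $\xi'$ is equivalent to $\xi$ with probability at least $1-2\delta$, and hence almost surely. So the conditional law of $\xi$ given $\cF$ is carried by the class of $\xi$. This class is countable, and therefore contains $\hat\xi$. It remains to prove the three propositions.

\subsubsection{Deconvolution: proof of Proposition \ref{p:dec}}

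\noindent\textbf{An averaging property.} Write $e^{-itP}=k_t(T)$. By Assumption \ref{H2}, $t\mapsto k_t(x)$ is the Fourier transform of a measure without atoms. Wiener's lemma gives a sequence $t\to\infty$ along which $k_t(x)\to0$ for every $x$. Along it, for every local $\psi$,
\begin{equation}\label{aver}
e^{itP}M_\psi e^{-itP}\to(\EE\psi)\,\mathrm{Id}\quad\text{weakly}.
\end{equation}
To see this, let $\EE\psi=0$ and test on local functions $u,v$, each either centred or equal to $1$. If both are centred, we get $\sum_{x,y}k_t(x)\overline{k_t(y)}\,\EE[\psi\,T_xu\,\overline{T_yv}]$. A term vanishes unless each of the three supports meets another one, which leaves finitely many $(x,y)$. If $u=1$, then $e^{-itP}u$ is constant and finitely many $y$ remain. The case $v=1$ is the same, and $u=v=1$ gives $0$.

\medskip\noindent\textbf{Kernels that preserve $\cU$.} Let $\cK$ be the set of real symmetric $a\in\ell^1(\ZZ^d)$ with $a(T)\cU\subset\cU$. It is a closed convolution algebra containing $\delta_0$ and $p$. Let $\cK_0$ consist of its elements that vanish at $0$. For $a,b,c\in\cK_0$, the operator $M_\varphi a(T)M_\varphi b(T)M_\varphi c(T)M_\varphi$ preserves $\cU$ and equals
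\[
\sum_{x,y,z}a(x)b(y)c(z)\,M_{\varphi_0\varphi_x\varphi_{x+y}\varphi_{x+y+z}}T_{x+y+z}.
\]
For nonzero $x,y,z$, the product has mean $1$ if $z=x=-y$, and mean $0$ otherwise. Conjugate by $e^{itP}$ and apply \eqref{aver}. Since $\cU$ is weakly closed, the pointwise product $abc$ lies in $\cK_0$.

Put two nonzero sites in the same \emph{class} if all elements of $\cK$ agree on them, and let $\{0\}$ be a class. Each site has $p_t(x)>0$ for some $t$, so classes are finite. The products $bc$ with $b,c\in\cK_0$ separate the nonzero classes. Indeed, otherwise two evaluations on $\cK_0$ would be opposite, which $p_t\ge0$ forbids. By the Stone--Weierstrass theorem, multiplication by the indicator of a nonzero class preserves $\cK_0$. Hence all class indicators belong to $\cK$. Their complex span $\cA$ is a subring of the Laurent ring $\mathbb{C}[\ZZ^d]$.

\medskip\noindent\textbf{The classes are orbits.} Let $D$ be a finite union of classes and $l$ a prime. Then $\one_D^{*l}\equiv\one_{lD}$ modulo $l$, so $lD$ is a union of classes. It follows that $\sum_{x\in D}T_x^m\in\cA$ for all $m\ge1$. By Newton's identities, $\prod_{x\in D}(\lambda-T_x)$ has coefficients in $\cA$.

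The fraction field of $\mathbb{C}[\ZZ^d]$ is thus a finite Galois extension of that of $\cA$. Each automorphism sends $T_x$ to some $T_{\gamma x}$, with $\gamma x$ in the class of $x$, and $\gamma$ is additive. So the Galois group is a finite group $\Gamma\subset\mathrm{Aut}(p)$.

If $O$ is a $\Gamma$-orbit, then $\one_O$ is in the fixed field, so $a*\one_O\in\cA$ for some nonzero $a\in\cA$. Let $\Pi$ be the averaging over classes, that is, the projection onto the $\ell^2$-closure of $\cA$. It commutes with convolution by $a$, because $\cA$ is closed under adjoints. Hence $a*\Pi\one_O=a*\one_O$. The Laurent ring is a domain, so $\one_O=\Pi\one_O\in\cA$.

\medskip\noindent\textbf{All invariant functions.} The elements of $\cU$ are $\Gamma$-invariant. Let $\cV$ be the closed span of the translates of $\cU$. Let $\Gamma_z$ be the group of maps $x\mapsto z+\gamma(x-z)$, $\gamma\in\Gamma$, and put $\rho_z=\sum_{\sigma\in\Gamma_z}U_\sigma$. For $u\in\cU$ we have $\rho_0T_xu=\sum_\gamma T_{\gamma x}u\in\cU$ by the previous step. So $\rho_0\cV\subset\cU$, and it suffices to show that $\cV=L^2(\Omega)$.

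For a centred function $h$ on $\cC$, the space $\cV$ is preserved by
\[
W_z=M_{\varphi_z}\rho_z\,M_h\rho_0\,M_{\varphi_z}\rho_z
=\sum_{\sigma,\sigma'\in\Gamma_z}\sum_{\gamma\in\Gamma}\varphi_z\,h(\xi(\sigma0))\,\varphi_{\sigma\gamma z}\,U_{\sigma\gamma\sigma'} .
\]
Take $z=j$ if $d=1$ and $z=(j,j^2)$ if $d=2$. Let $j\to\infty$, and compute $\langle W_zu,v\rangle$ for local $u,v$.

If $\gamma\ne\mathrm{id}$, the three sites $z,\sigma0,\sigma\gamma z$ are far apart and each carries a centred factor. The supports of $U_{\sigma\gamma\sigma'}u$ and $v$ can cover only two of them, so the term vanishes. If $\gamma=\mathrm{id}$, the factor $\varphi_z^2$ is independent of the rest and has mean $1$. The factor $h(\xi(\sigma0))$ is then isolated unless $\sigma=\mathrm{id}$ or $\sigma'=\mathrm{id}$. Collecting these terms gives
\[
W_zu\to hu+(|\Gamma|-1)\big(\EE[hu]\,1+\EE[u]\,h\big)\quad\text{weakly}.
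\]
The $W_z$ are uniformly bounded, so this holds for all $u\in L^2(\Omega)$. Since $1$ and $h$ lie in $\cV$, we get $M_h\cV\subset\cV$. Being translation invariant, $\cV$ contains all local functions. \hfill$\square$

\subsubsection{Prediction: proof of Proposition \ref{p:pred}}

Write $I$ for mutual information, and put $a_j=I(Y_{-1};\xi_j\mid Y_0,\dots,Y_j)$. The process $(\xi_t,Y_t)$ is stationary, and $\xi_n$ is independent of $S$. By the chain rule and (B2),
\[
\sum_{j<n}a_j\le I(Y_0,\dots,Y_n;\xi_n)\le \log|\cC|\cdot\EE|\{S_0,\dots,S_n\}|=o(n).
\]
So there is a sequence of even $n$ along which, for every $l$,
\[
I(Y_{-l},\dots,Y_{-1};\xi_n\mid Y_0,\dots,Y_n)=a_n+\dots+a_{n+l-1}\to0 .
\]
Let $f=\prod_{t=0}^l h_t(Y_{-t})$. By Pinsker's inequality, $\EE[f\mid\cG_n]-\EE[f\mid Y_0,\dots,Y_n]\to0$ in $L^2$. The conditional mean of $f$ given $\xi$ and $(S_t)_{t\ge0}$ is the function \eqref{words}. Martingale convergence gives the claim for these functions, and density gives it on $\cU$. \hfill$\square$

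\subsubsection{Good scales}

The rest of the proof concerns Proposition \ref{p:track} and uses even times only. From now on we write $S_t,Y_t,p_t$ for $S_{2t},Y_{2t},p_{2t}$. This walk is symmetric and recurrent, satisfies the moment condition, and has $\hat p\ge0$. Its first coordinate $S^1$ is not identically zero. The letter $C$ denotes constants that depend only on $\mu$, until further notice. Put
\[
g_t=p_t(0),\qquad w_t=tg_t,\qquad G(t)=\sum_{s<t}g_s,\qquad R_t=\{S_0,\dots,S_{t-1}\}.
\]
By Fourier inversion, $g_t=\max_x p_t(x)$, and $g$ is nonincreasing and log-convex. In particular $w_t\le G(t)$.

Let $Q\ge32$ be a large absolute multiple of $4$. Let $\lambda_J$ be the least integer $\lambda\ge0$ with $\PP(\max_{s\le4J}|S^1_s|>\lambda)\le1/100$. A \emph{scale} is a power $J$ of $Q$ that is large enough for $\lambda_{J/Q}\ge1$. It is \emph{good} if $g_{QJ}\ge Q^{-2}g_J$. Define
\[
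\|x\|_J^2=1-\frac{p_{QJ}(x)}{g_{QJ}},\qquad \Lambda_J=\{x:\|x\|_J\le\tfrac12\},\qquad B_J=\{x\in\Lambda_J:5\lambda_{J/Q}<x^1\le5\lambda_J\}.
\]
The function $\|\cdot\|_J$ is symmetric and subadditive, since it is a weighted $L^2$ norm of $\theta\mapsto1-e^{i\theta\cdot x}$. The sets $B_J$ are disjoint. A piece of path is \emph{$J$-tame} if any two of its positions differ by a vector $x$ with $\|x\|_J\le1/8$ and $|x^1|\le2\lambda_{J/Q}$.

\begin{lem}\label{l:geo}
Let $J$ be a good scale.
\begin{enumerate}
\item[(a)] $|\Lambda_J|\le2Q^2/g_J$, and $\PP(\max_{s\le t}\|S_s\|_J>1/16)\le t/(400J)$ for $t\le4J$.
\item[(b)] For $2J\le t\le4J$, $\ \PP(\|S_t\|_J\le1/16,\ 9\lambda_{J/Q}<S^1_t\le\lambda_J)\ge1/3$.
\item[(c)] For a scale $\ell\le J/Q$, a path of $\ell$ steps is $J$-tame with probability at least $1-Q\ell/J$.
\end{enumerate}
Moreover, for any scales $J_0\le J_1$,
\begin{equation}\label{mass}
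G(J_1)\le(2Q+1)G(J_0)+2Q^2\sum_{J_0\le J<J_1,\ J\text{ good}}w_J .
\end{equation}
In particular, the sum of $w_J$ over the good scales is infinite.
\end{lem}

\begin{proof}
(a) On $\Lambda_J$ we have $p_{QJ}\ge\frac34g_{QJ}$, which bounds $|\Lambda_J|$. By log-convexity,
\[
\EE\|S_s\|_J^2=1-\frac{g_{QJ+s}}{g_{QJ}}\le\frac{2\log Q}{Q-1}\cdot\frac sJ .
\]
The second claim follows from the Markov and Ottaviani inequalities, for $Q$ large.

(b) By the minimality of $\lambda_{J/Q}$ and L\'evy's inequality, $\PP(|S^1_{4J/Q}|\ge\lambda_{J/Q})\ge1/200$. By symmetry and (B4), $\PP(|S^1_t|\le9\lambda_{J/Q})\le1/100$ for $Q$ large. Combine this with (a), the definition of $\lambda_J$, and symmetry.

(c) Suppose that $S^1$ oscillates by more than $2\lambda_{J/Q}$ during one of the $4J/(Q\ell)$ independent blocks of length $\ell$ in $[0,4J/Q]$. Then $\max_{s\le4J/Q}|S^1_s|>\lambda_{J/Q}$. So each block does this with probability at most $Q\ell/(4J)$. The norm is controlled by (a).

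Finally, $w_{QJ}\le Qw_J$ if $J$ is good, and $w_{QJ}\le w_J/Q$ otherwise. Summing gives
\[
\sum_{J_0\le J\le J_1}w_J\le2w_{J_0}+2Q\sum_{J_0\le J<J_1,\ J\text{ good}}w_J .
\]
Since $G(QJ)-G(J)\le Qw_J$, this yields \eqref{mass}.
\end{proof}

\subsubsection{Statistics with a large signal-to-noise ratio}

Put $X_t=\varphi(Y_t)$. A \emph{statistic} of length $\ell$ and degree $n$ is a polynomial
\[
f=\sum_{I\subset[0,\ell),\ |I|\le n}f_I\prod_{t\in I}X_t
\]
with coefficients in a Hilbert space. Given $S$, it has an expansion $\sum_F c(F)\varphi_F$ over sets $F\subset R_\ell$ with $|F|\le n$. When $\ell$ divides $m$, we write $f^{[m]}$ for the sum of the $m/\ell$ copies of $f$ shifted in time by $0,\ell,2\ell,\dots$

A number $K$ will be fixed below. All lengths in this subsection are required to satisfy
\begin{equation}\label{range}
K\le G(\ell)\le C_1K,\qquad\text{where } C_1=(2Q+1)Q^3+2Q^2 .
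\end{equation}
The \emph{noise} of $f$ is
\[
\nu(f)=\ell^{-1}\EE\big[\|f\|^2e_\ell\big],\qquad e_\ell=\exp\big(K|R_\ell|/8\ell\big).
\]
By (B2), $\EE e_\ell^2\le2$.

\begin{lem}\label{l:noise}
Let $f$ be a centred statistic of length $\ell$ and degree $n$.
\begin{enumerate}
\item[(i)] $\nu(f^{[m]})\le C\nu(f)$.
\item[(ii)] Let $M=f^{[J]}$, and let $M'$ be its shift by $3J$. The statistic $\Pi_J=M\otimes M'-\EE(M\otimes M')$, regarded as having length $4J$, satisfies $\nu(\Pi_J)\le CJ\,\nu(f)^2(1+C^nw_J/K)$.
\end{enumerate}
\end{lem}

\begin{proof}
(i) Let $f_b$, $c_b$, $R^b$ and $e^b$ be the statistic, its coefficients, the range and the weight of the $b$-th block. Up to translation, the last three depend only on the steps of that block. By convexity, $e_m$ is at most the average of the $e^b$. It is therefore enough to prove that $\EE[\|\sum_bf_b\|^2e^{a}]\le Cm\nu(f)$ for each block $a$.

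The $c_b(\emptyset)$ are i.i.d.\ and centred. Separating the term $b=a$ shows that they contribute at most $Cm\nu(f)$. For the other coefficients, the Cauchy--Schwarz inequality gives
\[
\sum_{F\ne\emptyset}\Big\|\sum_bc_b(F)\Big\|^2\le\sum_{b,b'}\sum_{F\neq\emptyset}\|c_b(F)\|^2\,\one\{\min F\in R^{b'}\},
\]
where the minimum is lexicographic. The terms with $|b-b'|\le2$ contribute at most $Cm\nu(f)$.

If $|b-b'|=k+2$ with $k\ge1$, there are $k$ blocks between $b$ and $b'$ that differ from $a$. Averaging over their steps replaces the indicator by at most $|R^{b'}|g_{k\ell}$. Since $|R^{b'}|\le(8\ell/K)e^{b'}$, we have
\[
\EE\big[\|f_b\|^2|R^{b'}|e^a\big]\le C\ell\nu(f)\cdot\ell/K .
\]
We conclude by $\ell\sum_{1\le k<m/\ell}g_{k\ell}\le G(m)\le C_1K$.

(ii) Number the four blocks of length $J$ from $0$ to $3$. Then $e_{4J}\le(e^0e^3)^{1/4}(e^1+e^2)/2$. By symmetry we treat the term with $e^1$.

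Given $S$, write $M=M_0+M_1$, where $M_1$ collects the monomials $\varphi_F$ such that $F$ meets $R^3$. Then $M_0$ and $M'$ are conditionally independent. Applying (B1) to $M_1$ and $M'$ gives
\[
\EE[\|M\|^2\|M'\|^2\mid S]\le\big(2\EE[\|M\|^2\mid S]+C^n\EE[\|M_1\|^2\mid S]\big)\,\EE[\|M'\|^2\mid S].
\]
Averaging over the steps of block $2$ replaces $\EE[\|M_1\|^2\mid S]$ by at most $n|R^3|g_J\,\EE[\|M\|^2\mid S]$. Also $|R^3|(e^3)^{1/4}\le C(J/K)e^3$. Blocks $0$, $1$ and $3$ are independent, so
\[
\EE[\|M\otimes M'\|^2e_{4J}]\le C(J\nu(M))^2(1+C^nw_J/K).
\]
Now use (i). Centring costs only a constant factor.
\end{proof}

A \emph{shape} is the translation class $[F]$ of a finite set $F\subset\ZZ^d$. A \emph{template} of degree $n$ is a centred statistic of degree $n$ with values in the $\ell^2$ space of $n$-point shapes, such that $f_I\ge0$ whenever $|I|=n$. Write $S_I=\{S_t:t\in I\}$. The \emph{signal} of a template is
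\begin{equation}\label{signal}
s(f)=\sum_{|F|=n}\EE\big[f([F])\varphi_F\mid S\big]=\sum_{I:\ |I|=|S_I|=n}f_I([S_I]).
\end{equation}
The equality holds because all other monomials involve fewer than $n$ sites. A template of length $\ell$ has \emph{strength} $\kappa$ if some function $V$ of the first $\ell$ steps satisfies
\[
0\le V\le\min(\ell,s(f)),\qquad \EE V\ge\kappa\ell .
\]

\begin{lem}\label{l:base}
Fix an integer $q\ge1$. For every large enough scale $\ell_0$, with $K=G(\ell_0)$, there is a template of degree $2$, length $\ell_0$ and strength $1/4$ whose noise is at most $CK/q$.
\end{lem}

\begin{proof}
Fix distinct good scales $J_1,\dots,J_q$, and identify $x\in B_{J_i}$ with the shape $[\{0,x\}]$. With $s=2J_i$, put
\[
A_i=\sum_{t<\ell_0-s}(X_tX_{t+s}-g_s),\qquad f=\frac1q\sum_iA_i\one_{B_{J_i}} .
\]
Take $V=q^{-1}\sum_{i,t}\one\{S_{t+2J_i}-S_t\in B_{J_i}\}$. Lemma \ref{l:geo}(b) gives strength $1/4$ for large $\ell_0$.

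To bound $A_i$, split the times by their residue modulo $s$. Given $\xi$ and the path up to time $t$, the term of index $t$ has mean $T_{S_t}u$, where $u=\varphi_0\sum_xp_s(x)\varphi_x-g_s$. Within one residue class, the terms minus these means are bounded martingale differences. Their sum has $L^4$ norm $O(\sqrt{\ell_0})$.

Expanding $u$ shows that $c(x)=\EE[u\,T_xu]$ is nonnegative, with $\sum_xc(x)\le Cg_s$. Given $S$, the sum of the $T_{S_t}u$ over the class is a polynomial of degree $2$, with second moment $\sum_{t,t'}c(S_t-S_{t'})$. By (B1) and the Markov property, its squared $L^4$ norm is at most
\[
\frac{C\ell_0}{s}\Big\|\sum_{k<\ell_0/s}c(S_{ks})\Big\|_2\le\frac{C\ell_0}{s}\sup_x\EE\sum_{k<\ell_0/s}c(x+S_{ks})\le\frac{C\ell_0}{s}\,g_s\Big(1+\frac Ks\Big).
\]
Summing over the $s$ classes gives $\|A_i\|_4^2\le C_s\ell_0+Cg_sK\ell_0$, where $C_s$ depends on $s$. By recurrence, the first term is negligible as $\ell_0\to\infty$. The $B_{J_i}$ are disjoint and $|B_{J_i}|g_{2J_i}\le C$. The Cauchy--Schwarz inequality and $\EE e_{\ell_0}^2\le2$ now give $\nu(f)\le CK/q$.
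\end{proof}

\begin{lem}\label{l:double}
Let $f$ be a template of degree $n$ and strength $\kappa$, whose length $\ell$ is a scale. Let $\mathcal J$ be a finite nonempty set of good scales $J\ge2Q\ell/\kappa$ with $w_J\le A^{-n}K$, where $A$ is a large enough constant. Put $W=\sum_{J\in\mathcal J}w_J$ and $\ell'=Q\max\mathcal J$, and suppose that $\ell'$ satisfies \eqref{range}. Then there is a template of degree $2n$, length $\ell'$ and strength $\kappa^2/48$ whose noise is at most $C\nu(f)^2/W$.
\end{lem}

\begin{proof}
Given two $n$-point shapes and a vector $x$ with $x^1>0$, choose representatives with $\min F'-\max F=x$, in the lexicographic order, and form $[F\cup F']$. This map is injective, because $F$ consists of the first $n$ points of the union. It embeds the tensor product of the three $\ell^2$ spaces isometrically into the $\ell^2$ space of $2n$-point shapes. Using this embedding, put
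\[
f'=\frac1W\sum_{J\in\mathcal J}g_J\;\Pi_J^{[\ell']}\otimes\one_{B_J}.
\]
This is a template. The $B_J$ are disjoint, so Lemma \ref{l:noise} gives
\[
\nu(f')\le CW^{-2}\sum_Jg_J^2|B_J|\,J\nu(f)^2\le C\nu(f)^2/W .
\]

In each copy of $\Pi_J$, consider a block $b$ of length $\ell$ in $M$ and a block $b'$ in $M'$. Let $V_b,V_{b'}$ be the corresponding copies of $V$. The gap between the blocks lasts between $2J$ and $4J$ steps. Let $E_{bb'}$ be the event that both blocks are $J$-tame and that the displacement during the gap satisfies the conditions in Lemma \ref{l:geo}(b). On $E_{bb'}$, every difference between a site of block $b'$ and a site of block $b$ lies in $B_J$.

Let $V'$ be the sum of $(g_J/W)V_bV_{b'}\one_{E_{bb'}}$ over all $J$, all copies and all pairs $(b,b')$. All terms in \eqref{signal} are nonnegative, so $V'\le s(f')$. Moreover
\[
V'\le\sum_J\frac{g_J}{W}\cdot\frac{\ell'}{4J}\cdot J^2=\frac{\ell'}4 .
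\]
By Lemma \ref{l:geo}(c), $\EE[V_b;\ b\text{ tame}]\ge\kappa\ell/2$. The two blocks and the gap are independent. Hence $\EE V'\ge\frac13(\kappa/2)^2\ell'/4$.
\end{proof}

\begin{lem}\label{l:iter}
For every large enough $A$, there exist $K$, an integer $n\ge2$, a template $f$ of degree $n$, length $\ell$ and strength $16^{-n}$, and a good scale $N\ge Q^{n+1}\ell$, such that $\ell$ and $N$ satisfy \eqref{range} and $\nu(f)\le A^{-n}w_N$.
\end{lem}

\begin{proof}
Start from the template $f_0$ of Lemma \ref{l:base}, with $q$ large in terms of $A$. Put $n_j=2^{j+1}$ and $J_0=Q^3\ell_0$, so that $G(J_0)\le Q^3K$. We scan the good scales $J\ge J_0$ in increasing order.

At the start of stage $j$ we have a template $f_j$ of degree $n_j$ and length $\ell_j$, and all unscanned scales are at least $Q^{n_j+1}\ell_j$. We scan a set $\mathcal J$ of scales until $\sum_{J\in\mathcal J}w_J\ge K/(2n_j)$, and then $2n_j+1$ further scales. If we meet a scale $N$ with $w_N\ge A^{-n_j}K$, we stop at once. Otherwise Lemma \ref{l:double}, applied to $\mathcal J$, gives $f_{j+1}$. The further scales ensure the required separation at the next stage.

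The values $w_J$ scanned in stage $j$, excluding a stopping scale, sum to at most
\[
\frac K{2n_j}+(2n_j+2)A^{-n_j}K\le K2^{-j-1}.
\]
The total over all stages is at most $K$. By \eqref{mass}, all the lengths used, and the stopping scale, satisfy \eqref{range}. The process must stop, because the sum of $w_J$ over the good scales is infinite.

The strengths satisfy $\kappa_{j+1}=\kappa_j^2/48$ and $\kappa_0=1/4$, so $\kappa_j\ge16^{-n_j}$. In particular $Q^{n_j+1}\ge2Q/\kappa_j$, as Lemma \ref{l:double} requires. For the noise, $\nu(f_{j+1})\le2Cn_j\nu(f_j)^2/K$ with $C\ge1$. Thus $y_j=4Cn_j\nu(f_j)/K$ satisfies $y_{j+1}\le y_j^2$. Choose $q$ so that $y_0\le A^{-4}$. Then $\nu(f_j)\le A^{-2n_j}K$ for all $j$, and at the stopping stage this is at most $A^{-n_j}w_N$.
\end{proof}

\subsubsection{A test for the position of the walker}

\begin{lem}\label{l:test}
For every $a>0$ there are $\varrho\in(0,1/2)$ and an integer $L$ with the following property. For each $k\ge1$ there exist a finite set $D_k\subset\{x:0<x^1\le kL\}$, a set $\cT_k\subset\cC^{kL}\times\cC^{D_k}$, and an event $E_k$ determined by the first $kL$ steps and $\xi|_{D_k}$, such that:
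\begin{enumerate}
\item[(i)] $\PP(E_k)\ge\varrho^k$, and $((Y_t)_{t<kL},\xi|_{D_k})\in\cT_k$ on $E_k$;
\item[(ii)] $\PP((y,\xi|_{D_k})\in\cT_k)\le\varrho^{ak}$ for every fixed word $y$.
\end{enumerate}
\end{lem}

\begin{proof}
Take $f,n,N$ from Lemma \ref{l:iter}. Put $\kappa=16^{-n}$, $\Lambda=\Lambda_N$ and $\Lambda^\circ=\{x:\|x\|_N\le1/8\}$. For a word $y$ of length $N$, let $f^{[N]}(y)$ be the value of the statistic on $y$, and put
\[
Z(y,\xi)=\sum_{F\subset\Lambda,\ |F|=n}f^{[N]}(y)([F])\,\varphi_F .
\]
Each shape has at most $|\Lambda|$ representatives in $\Lambda$. So $\EE Z(y,\xi)^2\le|\Lambda|\,\|f^{[N]}(y)\|^2$ for fixed $y$.

\medskip\noindent\textbf{One round.} Start the walk at any point of $\Lambda^\circ$. Let $H$ be the event that $\|S_t-S_0\|_N\le1/4$ for all $t\le N$. On $H$ the walk stays in $\Lambda$, so \eqref{signal} gives $\EE[Z(Y,\xi)\mid S]\ge\sum_bV_b$, the sum running over the blocks of length $\ell$.

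The event $H$ occurs if block $b$ is $N$-tame and the pieces of path before and after it each stay within $1/16$ of their starting points. Lemma \ref{l:geo} therefore gives $\EE[\one_H\sum_bV_b]\ge\kappa N/4$. As $\sum_bV_b\le N$, we get
\[
\PP\Big(H,\ \sum_bV_b\ge\kappa N/8\Big)\ge\kappa/8 .
\]
Given $S$, $Z(Y,\xi)$ is a polynomial of degree at most $2n$ in the $\varphi_x$. By (B1), $\PP(H,\ Z\ge\kappa N/8)\ge2\varrho_0$ with $\varrho_0=C^{-n}$.

Accept the pair $(y,\xi|_\Lambda)$ if
\[
Z(y,\xi)\ge\kappa N/8\quad\text{and}\quad\|f^{[N]}(y)\|^2\le\varrho_0^{-1}\,\EE\|f^{[N]}\|^2 .
\]
By Markov's inequality, $H$ and acceptance of the true pair occur together with probability at least $\varrho_0$. By Chebyshev's inequality and Lemma \ref{l:noise}(i), a fixed word is accepted with probability at most
\[
C^n|\Lambda|\nu(f)/N\le C^n\nu(f)/w_N\le(C/A)^n .
\]

\medskip\noindent\textbf{Several rounds.} Let $\bar x\in\Lambda$ have maximal first coordinate. This coordinate is positive because $B_N\ne\emptyset$. The sets $3j\bar x+\Lambda$, $1\le j\le k$, are disjoint. Let $D_k$ be their union.

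A \emph{move} takes $QN$ steps. It goes either from a point of $z+\Lambda$ into $z+\Lambda^\circ$, or from a point of $z+\Lambda^\circ$ into $z+\bar x+\Lambda^\circ$. Each such displacement has norm at most $3/4$, and hence probability at least $\frac7{16}g_{QN}$. Lemma \ref{l:geo}(a) gives $|\Lambda^\circ|\ge1/(2g_N)$. So each move succeeds with probability at least $1/(5Q^2)$.

Round $j$ consists of four moves that lead into $3j\bar x+\Lambda^\circ$, followed by $N$ steps. The set $\cT_k$ requires that, for each $j$, the observations of these $N$ steps be accepted against the colours of $3j\bar x+\Lambda$. The event $E_k$ requires in addition that all the moves succeed and that $H$ hold in each round.

Different rounds use the colours of disjoint sets. Hence (i) holds with $\varrho=(5Q^2)^{-4}\varrho_0\ge C^{-n}$ and $L=\max(4\bar x^1,(4Q+1)N)$. The probability in (ii) is at most $(C/A)^{nk}$, which is at most $\varrho^{ak}$ when $A$ is large.
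\end{proof}

\subsubsection{Tracking: proof of Proposition \ref{p:track}}

Fix $\chi\in(1,\min(2,\beta/2))$, put $\varepsilon=(\chi-1)/8$, and apply Lemma \ref{l:test} with $a=24/\varepsilon$. Constants may now depend on $p$, $\varrho$ and $L$.

\medskip\noindent\textbf{Ladder steps.} Let $\tau$ be the first time at which $S^1>0$, and let $h=\max_{t\le\tau}|S_t|$. By (B5), $\EE(\tau\wedge t)\le C\sqrt t$. With $t=\lceil(\log x)^\beta\rceil$ and $x$ large,
\[
\PP(h>x)\le\PP(\tau>t)+\EE(\tau\wedge t)\,\PP(|S_1|>x/t)\le C(\log x)^{-\beta/2}.
\]
Hence $\EE\log^\chi(h+2)<\infty$.

By Lemma \ref{l:geo}, there are arbitrarily large good scales $J$ with $w_J\ge1/J$. For such a scale, $|\Lambda_J|\le CJ^2$. Put $k_0=\lfloor\varepsilon\log J/(2\log(1/\varrho))\rfloor$. For $J$ large,
\[
\varrho^{ak_0}\le J^{-8},\qquad k_0L\varrho^{-k_0}\le J^\varepsilon .
\]

Cut the path at the strict ascending ladder epochs of $S^1$, and group the pieces in batches of $k_0L$. A batch lasts at least $k_0L$ steps and raises $S^1$ by at least $k_0L$. It \emph{succeeds} if $E_{k_0}$ occurs for the walk and the scenery seen from its starting point. Different batches use the colours of disjoint sets, so the batches together with their outcomes are i.i.d.

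A \emph{cycle} is a run of batches that ends with the first success. Cycles are i.i.d., and contain at most $J^\varepsilon$ ladder steps on average. Let $\Delta$ be the duration of a cycle and $\Xi$ its largest displacement. The latter is at most the number of ladder steps times the largest copy of $h$. Wald's identity gives
\begin{equation}\label{cycle}
\EE(\Delta\wedge t)\le CJ^\varepsilon\sqrt t,\qquad \EE\log^\chi(\Xi+2)\le CJ^\varepsilon .
\end{equation}

\medskip\noindent\textbf{The cost of describing a cycle.} Give an increment $(t,z)\in\ZZ_{\ge0}\times\ZZ^d$ the cost
\[
2\log(t+2)+\begin{cases}\log(2|\Lambda_J|)&\text{if }z\in\Lambda_J,\\ (d+1)\log(|z|+2)+C&\text{otherwise.}\end{cases}
\]
We choose $C$ so that $\sum e^{-\mathrm{cost}}\le1$. The start of its successful batch splits a cycle into two increments.

Both displacements lie in $\Lambda_J$ unless $\Delta>\sqrt J$, or the walk moves by more than $1/16$ in the norm $\|\cdot\|_J$ within $\sqrt J$ steps. By \eqref{cycle} and Lemma \ref{l:geo}(a), this exceptional event has probability at most $CJ^{-1/8}$. By H\"older's inequality, the mean of $\log(\Xi+2)$ on this event is at most $CJ^{\varepsilon/\chi-(1-1/\chi)/8}=C$. Also $\EE\log(\Delta+2)\le2\varepsilon\log J+C$. The mean cost of a cycle is therefore at most
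\[
(4+8\varepsilon)\log J+C\le6\log J
\]
for $J$ large. We now fix such a $J\ge3$.

\medskip\noindent\textbf{Chains.} Choose $\alpha_1,\alpha_2$ with $\alpha_2<1$ and $2<\alpha_1<\alpha_2\beta$. For $k$ a power of $2$, put $m_k=\lfloor k^{\alpha_1}\rfloor$ and $r_k=\exp(k^{\alpha_2})$. A site $y$ is \emph{$k$-compatible} if there are points $(t_i,z_i)_{0\le i\le2k}$, starting at $(0,y)$, such that:
\begin{enumerate}
\item $t_i$ and $z_i^1$ are nondecreasing, and both increase by at least $k_0L$ after each odd index;
\item the increments have total cost at most $7k\log J$;
\item $t_{2k}\le m_k$, and $|z_i-y|\le r_k$ for all $i$;
\item $\big((Y_{t_i+t})_{t<k_0L},\ \xi(z_i+\cdot)|_{D_{k_0}}\big)\in\cT_{k_0}$ for every odd $i$.
\end{enumerate}

By \eqref{cycle}, the first $k$ cycles last longer than $m_k$ with probability $O(k^{1-\alpha_1/2})$. The moment condition gives
\[
\PP\Big(\max_{t\le m_k}|S_t|>r_k\Big)\le m_k\,\PP(|S_1|>r_k/m_k)=O(k^{\alpha_1-\alpha_2\beta}).
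\]
Both bounds are summable over powers of $2$. Together with the law of large numbers for the costs, they show that almost surely, for all large $k$,
\begin{equation}\label{true}
\max_{t\le m_k}|S_t|\le r_k\quad\text{and}\quad 0\text{ is $k$-compatible}.
\end{equation}

Now let $|y|>3r_k$, with $k$ large. The tests for $y$ involve only sites outside the ball of radius $r_k$ around $0$. When the walk stays in that ball up to time $m_k$, the word $(Y_t)_{t\le m_k}$ is determined by the path and the colours inside the ball. At most $J^{7k}$ sequences satisfy condition 2. Each one that also satisfies conditions 1 and 3 passes its $k$ tests, which use disjoint sets, with probability at most $J^{-8k}$. So the probability that the walk stays in the ball and $y$ is $k$-compatible is at most $J^{-k}$. The series $\sum_k(6r_{2k}+1)^dJ^{-k}$ converges. Hence almost surely, for all large $k$,
\begin{equation}\label{false}
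\text{no site with }3r_k<|y|\le3r_{2k}\text{ is $k$-compatible}.
\end{equation}

\medskip\noindent\textbf{Conclusion.} Choose $k_*$ so that \eqref{true} and \eqref{false} hold for all $k\ge k_*$ with probability at least $1-\delta$. For $n\ge m_{k_*}$, define $k^*$ by $m_{k^*}\le n<m_{2k^*}$. Let $Z_n$ be the first $z$ with $|z|\le r_{2k^*}$ such that $S_n+z$ is $k$-compatible for all $k_*\le k\le k^*$. Put $Z_n=0$ if there is none. This depends only on $Y_0,\dots,Y_n$ and the scenery seen from $S_n$.

On the event above, $z=-S_n$ qualifies. Any qualifying $z$ has $|S_n+z|\le2r_{2k^*}$, and \eqref{false} then forces $|S_n+z|\le3r_{k_*}$. This proves Proposition \ref{p:track}, and Theorem \ref{th:up} follows. \hfill$\square$

\subsection{Proof of Theorem \ref{th:low}}

\subsubsection{Choice of the step law}

Let $u_k$ be the uniform law on $\{-a_k,\dots,a_k\}$, where $a_0=1$ and $a_k=\lceil\exp(ka_{k-1}\sqrt{N_k})\rceil$. For $0<s\le s_0$, put
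\[
p=\delta_0+s\Big(\frac{\delta_1+\delta_{-1}}2-\delta_0\Big)+\sum_{k\ge1}\frac{u_k-\delta_0}{N_k}.
\]
Let $p^{(k)}$ be the law with $s=s_0$ in which only the first $k$ terms of the series are kept. It is symmetric with finite support, hence recurrent. By (B6) and monotone convergence, we can choose the integers $N_k$ inductively so large that
\[
N_k\ge2kN_{k-1},\qquad\log N_k\ge ka_{k-1},\qquad\int_{-\pi}^{\pi}\frac{d\theta}{1-\hat p^{(k-1)}(\theta)+4/N_k}\ge k .
\]
Since $1-\hat p\le1-\hat p^{(k-1)}+4/N_k$, the law $p$ is recurrent for every $s\le s_0$. We choose $s$ so that Assumption \ref{H2} holds, as explained in Section \ref{sec:est}.

We have $\log a_k\le1+\sqrt{N_k}\log N_k$. Hence $\sum_k(\log a_k)^\beta/N_k<\infty$ for every $\beta<2$. The entropy of $p$ is at most the entropy of the mixing weights plus $s\log2+\sum_k\log(2a_k+1)/N_k$. This is less than $\eta$ when $s_0$ is small and $N_1$ is large.

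\subsubsection{Reconstruction would reveal a hidden jump}

Say that a step has type $k$ if it is drawn from $u_k$. Let $\tau$ be the time of the first such step, and let $U=S_\tau-S_{\tau-1}$. With probability tending to $1$ as $k\to\infty$, we have $\tau\le kN_k$ and no step of larger type occurs before $\tau$. Kolmogorov's inequality then gives, with probability tending to $1$,
\begin{equation}\label{short}
|\{S_0,\dots,S_{\tau-1}\}|\le3k^{3/4}a_{k-1}\sqrt{N_k}=o(\log a_k).
\end{equation}

Let $\mathcal H$ be generated by $\tau$, all the steps other than $U$, and $\xi(S_\tau+\cdot)$. Then $U$ has law $u_k$ and is independent of $\mathcal H$, and $(Y_t)_{t\ge\tau}$ is $\mathcal H$-measurable. Given $\mathcal H$, and on the event \eqref{short}, the word $(Y_t)_{t<\tau}$ takes at most $a_k^{o(1)}$ values. The same is therefore true of any estimator $\hat U$ based on $\mathcal H$ and $Y$. So for every fixed $r$,
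\begin{equation}\label{guess}
\PP(|\hat U-U|\le r)\le o(1)+\frac{(2r+1)a_k^{o(1)}}{2a_k+1}\to0 .
\end{equation}

Suppose that reconstruction is possible. Then a function of $Y$ equals $x\mapsto\xi(W\pm x)$ for some finite random integer $W$, whose law does not depend on $k$. Almost surely $\xi$ is invariant under no nontrivial translation or reflection. Aligning the reconstruction with $\xi(S_\tau+\cdot)$ therefore determines $W-S_\tau$. Since $S_{\tau-1}$ is $\mathcal H$-measurable, we obtain the estimator $\hat U=U-W$. For $r$ with $\PP(|W|\le r)\ge1/2$, this contradicts \eqref{guess}. \hfill$\square$

\section{Some background on polynomials and random walks}\label{app:back}

\begin{enumerate}
\item[(B1)] \emph{Hypercontractivity} \cite[Chapter 10]{OD}. Let $f$ be a multilinear polynomial of degree at most $n\ge1$ in the $\varphi_x$. Then $\|f\|_4\le C^n\|f\|_2$, with $C$ depending only on $\mu$. By Minkowski's inequality this extends to coefficients in a Hilbert space. If $f$ is real, then $\PP(f\ge\EE f)\ge C^{-n}$.

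\item[(B2)] \emph{Range.} For any random walk, $\EE|R_t|\le2t/G(t)$ and $\EE|R_t|^k\le k!\,(\EE|R_t|)^k$. The first bound holds because each site of $R_t$ is visited $G(t)$ times on average in the $t$ steps starting at its first visit. For the second, expand $|R_t|^k$ over ordered first-visit times. The number of new sites from any time onwards is at most the range of the shifted path, and the Markov property applies.

\item[(B3)] \emph{Maximal inequalities} \cite{Pe}. A real symmetric walk satisfies L\'evy's inequality $\PP(\max_{s\le t}|S_s|\ge\lambda)\le2\PP(|S_t|\ge\lambda)$. Ottaviani's inequality states that
\[
\PP\Big(\max_{s\le t}\|S_s\|>2r\Big)\min_{s\le t}\PP(\|S_s\|\le r)\le\PP(\|S_t\|>r).
\]
Its proof uses only that $\|\cdot\|$ is symmetric and subadditive.

\item[(B4)] \emph{Kolmogorov--Rogozin inequality} \cite{Pe}. Suppose that a real variable gives mass at most $1-\delta$ to every interval of length $\lambda$. Then a sum of $k$ independent copies gives mass at most $Cl/\sqrt{k\delta}$ to every interval of length $l\lambda$, $l\ge1$, where $C$ is absolute.

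\item[(B5)] \emph{Ladder epochs} \cite[Section XII.7]{Fe}. For a nondegenerate symmetric real walk, the first strict ascending ladder epoch satisfies $\PP(\tau>t)=O(t^{-1/2})$.

\item[(B6)] \emph{Recurrence criterion} \cite{Sp}. An irreducible symmetric walk on $\ZZ$ is recurrent if and only if $\int_{-\pi}^\pi(1-\hat p(\theta))^{-1}d\theta=\infty$.
\end{enumerate}

\begin{thebibliography}{LMM04}
\bibitem[BCG12]{BCG} J. Bigot, C. Christophe and S. Gadat. Random action of compact Lie groups and minimax estimation of a mean pattern. \emph{IEEE Trans. Inform. Theory} 58, 2012.
\bibitem[BK96]{BK} I. Benjamini and H. Kesten. Distinguishing sceneries by observing the scenery along a random walk path. \emph{J. Anal. Math.} 69, 1996.
\bibitem[BL17]{BL} Q. Berger and H. Lacoin. The high-temperature behavior for the directed polymer in dimension $1+2$. \emph{Ann. Inst. Henri Poincar\'e Probab. Stat.} 53, 2017.
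\bibitem[dHS06]{dHS} F. den Hollander and J. E. Steif. Random walk in random scenery: a survey of some recent results. arXiv:math/0608219, 2006.
\bibitem[Fel71]{Fe} W. Feller. \emph{An Introduction to Probability Theory and Its Applications}, Vol. II. Wiley, 1971.
\bibitem[FTY11]{FTY} H. Finucane, O. Tamuz and Y. Yaari. Scenery reconstruction on finite abelian groups. arXiv:1105.5569, 2011.
\bibitem[HMM11]{HMM} A. Hart, F. Machado and H. Matzinger. Information recovery from observations by a random walk having jump distribution with exponential tails. arXiv:1110.6853, 2011.
\bibitem[JL25]{JL} S. Junk and H. Lacoin. Coincidence of critical points for directed polymers for general environments and random walks. Preprint, 2025.
\bibitem[Lac10]{La} H. Lacoin. New bounds for the free energy of directed polymers in dimension $1+1$ and $1+2$. \emph{Comm. Math. Phys.} 294, 2010.
\bibitem[Lin99]{Li} E. Lindenstrauss. Indistinguishable sceneries. \emph{Random Structures Algorithms} 14, 1999.
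\bibitem[LM02]{LM} M. L\"owe and H. Matzinger. Scenery reconstruction in two dimensions with many colors. \emph{Ann. Appl. Probab.} 12, 1322--1347, 2002.
\bibitem[LMM04]{LMM} M. L\"owe, H. Matzinger and F. Merkl. Reconstructing a multicolor random scenery seen along a random walk path with bounded jumps. \emph{Electron. J. Probab.} 9, 2004.
\bibitem[Mat05]{Ma} H. Matzinger. Reconstructing a two-color scenery by observing it along a simple random walk path. \emph{Ann. Appl. Probab.} 15, 778--819, 2005.
\bibitem[O'D14]{OD} R. O'Donnell. \emph{Analysis of Boolean Functions}. Cambridge University Press, 2014.
\bibitem[Pet95]{Pe} V. V. Petrov. \emph{Limit Theorems of Probability Theory}. Oxford University Press, 1995.
\bibitem[Pop06]{Po} S. Popa. Strong rigidity of II$_1$ factors arising from malleable actions of $w$-rigid groups, I. \emph{Invent. Math.} 165, 2006.
\bibitem[She64]{Sh} L. A. Shepp. Recurrent random walks with arbitrarily large steps. \emph{Bull. Amer. Math. Soc.} 70, 1964.
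\bibitem[Spi76]{Sp} F. Spitzer. \emph{Principles of Random Walk}. Springer, 1976.
\bibitem[vH12]{vH} R. van Handel. On the exchange of intersection and supremum of $\sigma$-fields in filtering theory. \emph{Israel J. Math.} 192, 2012.
\bibitem[Wie64]{Wi} H. Wielandt. \emph{Finite Permutation Groups}. Academic Press, 1964.
\end{thebibliography}

\end{document}
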